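\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\setlist[enumerate]{font=\upshape}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\LQ}{\mathscr{L}_Q}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\bu}{{\scriptscriptstyle\bullet}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
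\DeclareMathOperator{\Cyl}{Cyl}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}

\title{Lie's third theorem for shifted symplectic derived groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $\Z$-graded dg manifold integrates to a derived Lie $\infty$-groupoid, and that shifted symplectic structures and lagrangian submanifolds integrate with it. This covers finite-dimensional BV and BFV models with open or reducible gauge algebras. For a Lie $n$-algebroid we obtain more: it is isomorphic to the differentiation of a Lie $(n+1)$-groupoid of the expected finite dimension, and of a Lie $n$-groupoid if its monodromy is uniformly discrete. In particular every Courant algebroid integrates to a $2$-shifted symplectic Lie $3$-groupoid, and every transitive one to a $2$-shifted symplectic Lie $2$-groupoid.
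\end{abstract}

\keywords{Derived Lie $n$-groupoids, shifted symplectic structures, dg manifolds, Lie $n$-algebroids, Courant algebroids, BFV model, integration.}

\maketitle
\tableofcontents

\section{Introduction}

Lie's third theorem has long been a source of problems in Poisson geometry. A Poisson manifold is the infinitesimal form of a symplectic groupoid, and Liu, Weinstein and Xu \cite{LWX} asked which global object stands in the same relation to a Courant algebroid. \v{S}evera \cite{Se1} proposed a common answer. Poisson manifolds and Courant algebroids are the non-negatively graded dg manifolds with a symplectic form of degree $1$, resp.\ $2$ \cite{Ro}. A symplectic dg manifold of degree $m$ should integrate to a higher Lie groupoid with a multiplicative $2$-form on its $m$-simplices, that is, to an $m$-shifted symplectic groupoid \cite{CZ,PS}.

Gauge theory supplies a second class of symplectic dg manifolds, the BV and BFV models. These have ghosts in positive degrees and antighosts in negative degrees, so their global counterparts must be derived as well as stacky. A differential-geometric framework for such objects, the shifted symplectic derived Lie $n$-groupoids, was built by Cueca, Dorsch, Sjamaar and Zhu \cite{CDSZ}. Their main examples are symplectic quotients, where a groupoid action is given in advance. They suggest in \cite[\S\,7.4.2]{CDSZ} that the BFV model of a hamiltonian action is the Lie algebroid of its derived quotient. This raises the general question: does every symplectic dg manifold come from one of their groupoids?

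The known integration results mostly concern dg manifolds without negative degrees. Crainic and Fernandes \cite{CF} found the obstruction for Lie algebroids, and Tseng and Zhu \cite{TZ} showed that it disappears if stacky groupoids are allowed. Following Sullivan \cite{Su}, Getzler \cite{Ge} integrated nilpotent $L_\infty$-algebras and Henriques \cite{He} integrated Lie $n$-algebras to simplicial Banach manifolds. Rogers and Wolfson \cite{RW} then found finite-dimensional models of the latter. For a Lie $n$-algebroid, \v{S}evera and \v{S}ira\v{n} \cite{SS} constructed an infinite-dimensional integration, and also finite-dimensional local groupoids over coordinate charts, which carry the expected symplectic forms and glue up to homotopy. Nuiten \cite{Nu} proved that a finite-dimensional $L_\infty$-algebroid over a manifold integrates, up to quasi-isomorphism, to a higher stack. Special classes of Courant algebroids were integrated in \cite{LS,MT,SZ}.

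Our first main result answers the question with no restriction on the degrees. The meaning of ``integrates'' is given in Def.~\ref{def:integration}: near its units the groupoid carries a Maurer--Cartan form with values in the dg manifold, which identifies the objects and the tangent complexes.

\begin{theorem}[Thm.~\ref{thm:derived}]\label{thm:intro-derived}
Every $\Z$-graded dg manifold $\cZ$ integrates to a derived Lie $\infty$-groupoid $\cG_\bu$ with smooth horn maps. Every $m$-shifted symplectic structure on $\cZ$ integrates to one on $\cG_\bu$. Given a lagrangian dg submanifold of $\cZ$, one can choose $\cG_\bu$ so that the submanifold integrates to an $m$-shifted lagrangian morphism.
\end{theorem}

The proof has two steps. As in \cite{Ge,SS}, we first impose a gauge condition on maps from simplices to $\cZ$. The new difficulty is that a small simplex has degeneracies in all dimensions, and the gauge must be regular at every one of them, on forms of every degree. We therefore replace Dupont's gauge by Hodge theory. The $k$-simplex is an alcove of an affine Weyl group, for which the degeneracies are orthogonal projections. This gives an estimate independent of $k$ (Lemma~\ref{lem:regular}). The second step embeds the resulting local groupoid as an open part of a global one (Thm.~\ref{thm:global}). It is a variant of the Kan replacement of \cite{Zh} in which the horn maps remain smooth fibrations.

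Our second main result is a sharper statement for Lie $n$-algebroids. It is expressed in terms of \v{S}evera's differentiation functor $\Lie$ \cite{Se2,LRWZ}, and it holds up to isomorphism of dg manifolds.

\begin{theorem}[Thm.~\ref{thm:algebroid}]\label{thm:intro-algebroid}
Let $\cZ$ be a Lie $n$-algebroid with $r_p$ coordinates in degree $p$. There is a Lie $(n+1)$-groupoid $H_\bu$ with
\[
\Lie(H_\bu)\cong\cZ,\qquad\dim H_k=\sum_p\binom kp r_p.
\]
For $m\le n$, every $m$-shifted symplectic structure on $\cZ$ is the van Est image of one on $H_\bu$. If the monodromy of $\cZ$ is uniformly discrete, then $H_\bu$ can be taken to be a Lie $n$-groupoid.
\end{theorem}

As is usual for Lie groupoids, the spaces of a Lie $N$-groupoid are allowed to be non-Hausdorff from level $N$ on. Non-integrable Lie algebroids show that $n+1$ cannot be lowered in general. The case $n=2$ answers the question of Liu, Weinstein and Xu.

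\begin{corollary}[Cor.~\ref{cor:courant}]
Every Courant algebroid integrates to a finite-dimensional $2$-shifted symplectic Lie $3$-groupoid. Every transitive Courant algebroid integrates to a finite-dimensional $2$-shifted symplectic Lie $2$-groupoid.
\end{corollary}

We also confirm the suggestion of \cite{CDSZ} about the BFV model (Ex.~\ref{ex:bfv}).

Three questions are left open. In Thm.~\ref{thm:intro-derived} each $\cG_k$ has finite amplitude and finite-dimensional components, but we do not bound the dimensions of the components, and we do not truncate $\cG_\bu$ to a finite level. In Thm.~\ref{thm:intro-algebroid} we prove that the monodromy condition is sufficient, but not that it is necessary. Finally, our integrations depend on choices, and we prove no uniqueness statement.

\section{Preliminaries}

This section recalls the language of \cite{CDSZ} and defines what it means to integrate a dg manifold. Throughout, $\pm$ denotes a sign that depends only on the degrees involved. For a graded vector space $V$ we write $V^{\ge0}$ for its part in non-negative degrees.

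\subsection{Derived Lie groupoids}\label{sec:groupoids}

A \emph{derived manifold} is a graded manifold with coordinates in degrees $\le0$, equipped with a cohomological vector field $Q$. Its components may have different dimensions. The zeros of $Q$ in the body form the \emph{classical locus} $\pi_0$, and at each of them there is a tangent complex, concentrated in degrees $\ge0$. A \emph{fibration} is a morphism that is surjective on all graded tangent spaces. Pullbacks along fibrations exist \cite{BLX}. We call a fibration \emph{smooth} if at each classical point the kernel of its tangent map has no cohomology in positive degrees. Smooth fibrations are stable under pullback and composition.

For a simplicial derived manifold $\cY_\bu$ and a finite simplicial set $K$ we write $\cY^K=\Hom(K,\cY_\bu)$. A \emph{derived Lie $\infty$-groupoid} is a simplicial derived manifold whose horn maps $\cG_k\to\cG^{\Lambda^k_j}$ are fibrations admitting a section near every point of the target.

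\begin{definition}
A \emph{local derived groupoid} is a simplicial derived manifold $\cY_\bu$ whose boundary maps $\cY_k\to\cY^{\partial\Delta[k]}$ are fibrations and whose horn maps are smooth.
\end{definition}

By induction on cells, the first condition implies that $\cY^K$ is a derived manifold for every finite $K$, and that $\cY^L\to\cY^K$ is a fibration for $K\subseteq L$.

An \emph{$m$-shifted $2$-form} on $\cG_\bu$ has one component for each triple $(a,b,c)$ with $a\ge2$ and $a+b+c=m+2$. This component is an $a$-form of internal degree $b$ on $\cG_c$ that vanishes on degeneracies. We allow infinitely many components to be non-zero. The form is \emph{closed} if it is killed by the total differential $D=\delta\pm\LQ\pm d$.

Let $x\in\pi_0(\cG_0)$ and let $N^{-p}_x$ be the kernel of the tangent map of $\cG_p\to\cG^{\Lambda^p_p}$ at the constant simplex $x$, with $N^0_x=T_x\cG_0$. The \emph{tangent complex} $\bT_x\cG$ is the direct sum total complex of the double complex $N^\bu_x$. A closed $m$-shifted $2$-form defines, by means of the Eilenberg--Zilber shuffle map, an \emph{IM-pairing} $\lambda$ and a cochain map $\bT_x\cG\to\bT_x^*\cG[m]$. The form is \emph{symplectic} if this map is a quasi-isomorphism for all $x$ \cite[\S\,5]{CDSZ}. A morphism $\cG'_\bu\to\cG_\bu$ along which the form vanishes is \emph{lagrangian} if the induced map from the cone of $\bT_x\cG'\to\bT_x\cG$ to $\bT^*_x\cG'[m]$ is a quasi-isomorphism \cite[\S\,6]{CDSZ}.

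Suppose the horn maps are smooth. Then the \emph{reduced tangent complex}
\[
\bT^\red_x\cG=T_x\cG_0\oplus\bigoplus_{p\ge1}H^0(N^{-p}_x)[p]
\]
is a subcomplex of $\bT_x\cG$. The inclusion is a quasi-isomorphism, because the quotient has an exhaustive increasing filtration by $p$ with acyclic subquotients.

We shall also use the following normalization operator. Put $e_i=s_id_{i+1}$. For a vector-valued function $f$ on $k$-simplices, the simplicial identities show that
\begin{equation}\label{eq:normalize}
\nu(f)=(1-e_{k-1}^*)\cdots(1-e_1^*)(1-e_0^*)f
\end{equation}
vanishes on all degenerate simplices. The difference $f-\nu(f)$ is a sum of functions of the faces $d_1,\dots,d_k$.

\subsection{Differential graded manifolds}

A \emph{dg manifold} $\cZ$ consists of a manifold $M$, a graded vector bundle $\bigoplus_{j\ne0}E^j$ of finite total rank, and a cohomological vector field $Q$. Linear coordinates on $E^j$ have degree $-j$. Homogeneous functions are formal series in these coordinates with smooth coefficients, which includes the polynomial case. Setting the coordinates of positive degree to zero gives a derived manifold $\cZ^+$. We put $T^0_x\cZ=T_xM$ and $T^j_x\cZ=E^j_x$. At a classical point $x$ of $\cZ^+$ the linearization $\ell_x$ of $Q$ makes $T_x\cZ$ a complex. A \emph{Lie $n$-algebroid}, where $n\ge1$, is a dg manifold with coordinates in degrees $0,\dots,n$ only.

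An \emph{$m$-shifted symplectic structure} on $\cZ$ is a series $\omega=\omega_2+\omega_3+\cdots$ with the following properties: $\omega_a$ is an $a$-form of degree $m+2-a$, the series is closed for $d\pm\LQ$, and $\omega_2\colon T_x\cZ\to T_x^*\cZ[m]$ is a quasi-isomorphism at all classical points. A $Q$-invariant symplectic form of degree $m$ is an example.

By a \emph{dg submanifold} $\cL$ we mean a graded subbundle over a closed submanifold of $M$ to which $Q$ is tangent. It is \emph{lagrangian} if $\omega|_\cL=0$ and $T_x\cZ/T_x\cL\to T^*_x\cL[m]$ is a quasi-isomorphism at all classical points.

\subsection{Forms on simplices}\label{sec:forms}

Let $t_0,\dots,t_k$ be barycentric coordinates and let $y_i=t_0+\dots+t_{i-1}$. Then
\[
\Delta^k=\{0\le y_1\le\dots\le y_k\le1\}\subseteq\R^k,
\]
and each codegeneracy omits one coordinate $y_i$. We use the Euclidean metric of $\R^k$ and write $dy=dy_1\cdots dy_k$.

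Let $\Omega_k$ be the Banach space of forms $\alpha$ on $\Delta^k$ such that both $\alpha$ and its distributional differential are of H\"older class $C^{1/2}$. By dilating and mollifying, $\alpha$ and $d\alpha$ can be approximated uniformly and simultaneously by a smooth form and its differential. Hence Stokes' formula holds, and $\Omega_\bu$ is a simplicial Banach dg algebra.

Let $\Omega_k^\circ$ be the ideal of forms whose pullbacks to all proper faces vanish. Let $\pi_i$ be the projection from the $i$-th vertex to the opposite face. The operators $\beta\mapsto(1-t_i)^{k+3}\pi_i^*\beta$ are bounded, and applying them one face at a time extends any compatible family of forms on $\partial\Delta^k$ \cite{Su}. Thus
\begin{equation}\label{eq:split}
\Omega_k\cong\Omega(\partial\Delta^k)\oplus\Omega_k^\circ
\end{equation}
as graded Banach spaces. Let $r\colon\Omega_k\to\Omega_k^\circ$ be the projection.

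Finally let $C_k\subseteq\Omega_k$ be the complex of Whitney forms, which is isomorphic to the complex of simplicial cochains. Integration over the faces defines a simplicial projection $P\colon\Omega_k\to C_k$.

\subsection{Maurer--Cartan forms and main definition}

A \emph{Maurer--Cartan form} on a simplicial derived manifold $\cY_\bu$ is a family of morphisms of dg manifolds
\[
\theta_k\colon\cY_k\times T[1]\Delta^k\longrightarrow\cZ
\]
that is compatible with faces and degeneracies. Here the functions on the product are the smooth $\Omega_k$-valued functions on $\cY_k$. Formal series cause no difficulty, since any product of $k+1$ coordinates of positive degree pulls back to zero. In other words, $\theta$ is a map from $\cY_\bu$ to Sullivan's realization of $\cZ$.

For $u\in N^{-p}_x$ we have $T\theta_p(u)\in\Omega_p\otimes T_x\cZ$. The \emph{period} of $u$ is
\[
I(u)=\int_{\Delta^p}T\theta_p(u)\in T_x\cZ.
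\]
By Stokes' formula, $I\colon\bT_x^\red\cY\to T_x\cZ$ intertwines the differentials up to sign.

For a form $\alpha$ on $\cZ$, let $\theta_c^*\alpha$ denote its pullback as an $\Omega_c$-valued form on $\cY_c$. The \emph{transgression} of $\alpha$ has components
\[
\tau(\alpha)_c=\int_{\Delta^c}\theta_c^*\alpha,
\]
as in \cite{AKSZ,Se1}. They vanish on degeneracies. Stokes' formula gives
\[
d\tau(\alpha)_c=\pm\tau(d\alpha)_c,\qquad\LQ\tau(\alpha)_c=\pm\tau(\LQ\alpha)_c\pm\delta\tau(\alpha)_{c-1},
\]
with the signs of the Koszul rule. So $\tau$ is a map of total complexes. We absorb into $\tau$ the signs that convert this rule to the convention of \cite{CDSZ}.

\begin{definition}\label{def:integration}
A Maurer--Cartan form on a simplicial derived manifold $\cY_\bu$ with smooth horn maps is \emph{regular} if $\theta_0\colon\cY_0\to\cZ^+$ is an isomorphism and $I\colon\bT^\red_x\cY\to T_x\cZ$ is bijective at every classical point.

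A derived Lie $\infty$-groupoid $\cG_\bu$ with smooth horn maps \emph{integrates} $\cZ$ if some open simplicial subobject $\cY_\bu$ with $\cY_0=\cG_0$ carries a regular Maurer--Cartan form. A shifted form on $\cG_\bu$ \emph{integrates} $\omega$ if it restricts to $\tau(\omega)$ on $\cY_\bu$.
\end{definition}

\section{Local integration}\label{sec:local}

In this section we construct a local derived groupoid with a regular Maurer--Cartan form.

\subsection{The Hodge gauge}

\begin{lemma}\label{lem:hodge}
For $k\ge1$ there is a bounded operator $\hh$ of degree $-1$ on $\Omega^\circ_k$ with
\[
\hh^2=0,\qquad\hh P=P\hh=0,\qquad d\hh+\hh d=1-P.
\]
It is compact from the supremum norm to the $C^{1/2}$-norm, and its $L^2$-norm is at most $1/\pi$.
\end{lemma}

\begin{proof}
The simplex $\Delta^k$ is a fundamental domain for the group $W$ of signed permutations acting on the flat torus $(\R/2\Z)^k$. Each of its facets is fixed by a reflection. Extend $\alpha\in\Omega_k^\circ$ to a bounded form on the torus by the rule $w^*\alpha=\det(w)\alpha$. The extension commutes with $d$, since the boundary terms in Stokes' formula vanish. The only harmonic forms obeying this rule are the multiples of $dy$, so the harmonic projection is $P$.

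Let $\hh=d^*\mathsf G$, where $\mathsf G$ is the Green operator of the torus. The three identities are then standard. The least positive eigenvalue of the Laplacian is $\pi^2$, which gives the $L^2$-bound. By $L^q$-elliptic regularity, $\hh$ maps bounded forms boundedly to $C^\beta$ for every $\beta<1$, which gives compactness. The form $\hh\alpha$ is continuous and changes sign under reflections, so its pullback to each facet is zero. Finally $d\hh\alpha=\alpha-P\alpha-\hh d\alpha$ is of class $C^{1/2}$ on $\Delta^k$.
\end{proof}

Thus $\Omega_k^\circ=\R\,dy\oplus B_k\oplus K_k$, where $B_k=\im d$ and $K_k=\im\hh$, and $\hh\colon B_k\to K_k$ is inverse to $d$. Apply \eqref{eq:normalize} to the identity map of $\Omega_k$, and define the \emph{gauge operator}
\[
\gamma=d\hh\circ r\circ\nu(\mathrm{id})\circ(1-P)\colon\Omega_k\longrightarrow B_k.
\]
It kills degenerate forms and Whitney forms, and on $\Omega_k^\circ$ it is the projection $d\hh$.

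Let $T$ be a finite-dimensional graded Euclidean space. For $\ell\in\Omega_k\otimes\End T$, let $\|\ell\|$ be the supremum over $\Delta^k$ of the operator norm of $\ell$ on $\Lambda^\bu\R^k\otimes T$. Since the codegeneracies are orthogonal projections,
\begin{equation}\label{eq:degnorm}
\|s_i\ell\|=\|\ell\|.
\end{equation}

\begin{lemma}\label{lem:regular}
Let $\ell\in\Omega_k\otimes\End T$ and $\ell_0\in\End T$ have degree $1$. If $\|\ell-\ell_0\|<\pi$, then
\[
\eta\longmapsto\Bigl(\int_{\Delta^k}\eta,\ \gamma\eta,\ \gamma(d-\ell)\eta\Bigr)
\]
is an isomorphism from $\Omega_k^\circ\otimes T$ to $T[-k]\oplus(B_k\otimes T)\oplus(B_k\otimes T)[1]$.
\end{lemma}

\begin{proof}
The first two entries are the components of $\eta$ in $\R\,dy\otimes T$ and $B_k\otimes T$. So it suffices to show that the third entry is an isomorphism on $K_k\otimes T$. Put $\ell'=\ell-\ell_0$. Since $\hh\ell_0=\pm\ell_0\hh$ vanishes on $K_k\otimes T$, the composite of the third entry with $\hh$ is $1-\hh\ell'$ there.

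On $\Omega_k^\circ\otimes T$ this operator is injective, because $\hh\ell'$ has $L^2$-norm less than $1$. Moreover $\hh\ell'$ takes bounded sets to sets that are precompact in the $C^{1/2}$-norm. The formula
\[
d\hh\ell'\eta=(1-P)\ell'\eta-\hh\,d(\ell'\eta)
\]
then shows that $(\hh\ell')^2$ is compact on $\Omega_k^\circ\otimes T$. Hence $1-\hh\ell'$ is Fredholm of index zero, and so invertible. Its inverse preserves $K_k\otimes T=\im\hh$.
\end{proof}

We also need a Poincar\'e lemma with coefficients. The argument is a linear form of one in \cite{SS}.

\begin{lemma}\label{lem:poincare}
If $(d-\ell)^2=0$, then the complex of elements of $\Omega_k\otimes T$ that vanish on the horn $\Lambda^k_j$ is acyclic for $d-\ell$.
\end{lemma}

\begin{proof}
Place the $j$-th vertex at the origin and let $h$ be the radial homotopy operator. It preserves this complex, on which $h^2=0$ and $dh+hd=1$. Let $|\alpha|_\rho$ be the $C^{1/2}$-norm of the coefficient functions $y\mapsto\alpha(\rho y)$. Then $|h\alpha|_\rho\le C\int_0^\rho|\alpha|_u\,du$. It follows that $\eta_q=(h\ell)^q\eta$ satisfies $|\eta_q|_\rho=O((C\rho)^q/q!)$. The identity
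\[
d\eta_{q+1}=\ell\eta_q-h\bigl((d\ell)\eta_q\bigr)+h\ell\,d\eta_q
\]
gives $|d\eta_q|_1=O(C^q/(q-1)!)$, with a larger $C$. So $1-h\ell$ is invertible.

For a cocycle $\eta$ put $\zeta=(1-h\ell)^{-1}h\eta$ and $\eta'=\eta-(d-\ell)\zeta$. Then $h\zeta=0$, so $h\eta'=h\eta-(1-h\ell)\zeta=0$. As $\eta'$ is a cocycle, $\eta'=hd\eta'=h\ell\eta'$, and therefore $\eta'=0$.
\end{proof}

\subsection{Gauge-fixed simplices}

We use derived manifolds modelled on graded Banach spaces $V^0\oplus\dots\oplus V^a$. In charts, a morphism of these is a smooth map in degree $0$. In degree $j>0$ it is a sum of bounded multilinear maps of total weight $j$ that depend smoothly on the point of $V^0$. The inverse function theorem holds for such morphisms: one inverts in degree $0$ and then solves by induction on $j$.

The maps of graded manifolds $\phi\colon T[1]\Delta^k\to\cZ$, with parameters in degrees $\le0$, form such a Banach derived manifold $\cX_k$. We only need maps that land in a chart of $\cZ$. If the chart is modelled on $T$, these maps form an open part of $(\Omega_k\otimes T)^{\ge0}$, with cohomological vector field $\phi\mapsto Q(\phi)-d\phi$. Its linearization at a point $\phi$ of the body is $-(d-\ell_\phi)$, where $\ell_\phi\in\Omega_k\otimes\End T$ is the Jacobian matrix of $Q$ evaluated on $\phi$. The classical points are the dg maps. At such a point $d-\ell_\phi$ is the differential of the dg module $\phi^*T\cZ$, which does not depend on the chart. We have $\cX_0=\cZ^+$.

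\begin{theorem}\label{thm:local}
For every dg manifold $\cZ$ there is a local derived groupoid $\cY_\bu\subseteq\cX_\bu$, finite-dimensional in each level, on which evaluation is a regular Maurer--Cartan form.
\end{theorem}

\begin{proof}
Choose metrics on $M$ and on the $E^j$, and connections on the $E^j$. Normal coordinates and parallel transport give charts $\kappa_x\colon\cZ|_{U_x}\to T_x\cZ$ that depend smoothly on $x\in M$. For a simplex $\phi$ we let $x\in M$ be the base point of its first vertex, and we compute in the chart $\kappa_x$. We write $\ell_x$ for the Jacobian matrix of $Q$ at the centre of this chart, whether or not $x$ is classical. Call $\phi$ \emph{small} if its base map takes values in $U_x$ and $\|\ell_\phi-\ell_x\|<\pi$. This is an open condition on the body.

\emph{Step 1: construction.} Put $\cY_0=\cZ^+$. Suppose that $\cY_\bu$ has been constructed below level $k$ and that its boundary maps are fibrations. Let $\cW_k$ be the space of small $k$-simplices whose faces lie in $\cY_{k-1}$. By \eqref{eq:split}, it is an open part of a bundle over an open part of $\cY^{\partial\Delta[k]}$, with fibre $(\Omega_k^\circ\otimes T_x\cZ)^{\ge0}$. On $\cW_k$ consider
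\[
a(\phi)=\int_{\Delta^k}\kappa_x\phi,\qquad g(\phi)=\gamma(\kappa_x\phi).
\]
On a derived manifold $Q$ kills the functions of degree $0$, and in particular the functions of $x$. Therefore $Qg=\pm\gamma(d\phi-Q(\phi))$ in the chart $\kappa_x$. By Lemma~\ref{lem:regular}, the fibre derivative of $(a,g,Qg)$ is an isomorphism at every point of the body. Hence
\[
\cY_k=\{\,g=0,\ Qg=0\,\}\subseteq\cW_k
\]
is a finite-dimensional graded submanifold, on which the boundary and $a$ are local coordinates. It is $Q$-invariant because $Q^2=0$. Thus $\cY_k\to\cY^{\partial\Delta[k]}$ is a fibration of derived manifolds, with fibres modelled on $(T_x\cZ[-k])^{\ge0}$.

\emph{Step 2: degeneracies.} Let $\phi$ be the universal simplex over $\cY_{k-1}$. The faces of $s_i\phi$ lie in $\cY_{k-1}$ by induction. The simplex $s_i\phi$ has the same first vertex and the same image as $\phi$, so it is small by \eqref{eq:degnorm}. Both $g$ and $Qg$ vanish on it, since $\gamma$ kills degenerate forms. So $s_i$ maps $\cY_{k-1}$ to $\cY_k$, which completes the induction.

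\emph{Step 3: the horn maps are smooth.} Let $\phi\in\cY_k$ be classical and put $\nabla=d-\ell_\phi$. Let $\eta\in T_\phi\cY_k$ be a cocycle of degree $i\ge1$ that vanishes on $\Lambda^k_j$. By Lemma~\ref{lem:poincare} we have $\eta=\nabla\zeta$, where $\zeta$ has degree $i-1\ge0$ and vanishes on the horn.

By Lemma~\ref{lem:regular}, $\gamma\nabla$ is surjective in every degree on forms that vanish on the boundary, both for $\phi$ and for its faces of positive dimension. We can therefore add to $\zeta$ a term $\nabla\xi$, with $\xi$ vanishing on the horn, so that the linearization of $g=0$ holds on the $j$-th face. A second such term, with $\xi\in\Omega_k^\circ\otimes T_x\cZ$, makes it hold on $\Delta^k$. The linearization of $Qg=0$ for $\zeta$ is the linearization of $g=0$ for $\nabla\zeta=\eta$, so it holds too. Thus $\zeta\in T_\phi\cY_k$, and $\eta$ is a coboundary in the kernel of the horn map.

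\emph{Step 4: regularity.} At a constant classical simplex $x$, the subcomplex $(C_k\otimes T_x\cZ)^{\ge0}$ satisfies the linearized equations on all faces, since $\gamma$ kills Whitney forms. By Step~1 it has the dimension of $T_x\cY_k$, so the two are equal. Hence $N_x^{-p}$ consists of the cochains of degree $\ge0$ supported on the top cell and the last face. An element of degree $0$ is a pair $(v,v')\in T_x^{-p}\cZ\oplus T_x^{1-p}\cZ$. It is a cocycle exactly when $v'=\pm\ell_xv$, and its period is $v$. So $I$ is bijective on $\bT_x^\red\cY$.

Finally we keep only the components of $\cY_k$ that contain constant simplices. This preserves all the properties above and makes the bodies second countable.
\end{proof}

\section{From local to global groupoids}\label{sec:global}

The horn maps of a local derived groupoid need not be surjective. In this section we repair this by admitting new simplices, each of which is a finite contractible complex made of old ones.

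\subsection{A Kan complex of shapes}

Let $S$ be a simplicial set and let $\sigma\mapsto D_\sigma$ be a functor from its category of simplices to finite simplicial sets. For a map $K\to S$ let $D_K$ be the colimit of $D$ over the simplices of $K$. This defines $D_{\partial\sigma}$ for a simplex $\sigma$, and $D_\lambda$ for a horn $\lambda$ in $S$.

\begin{lemma}\label{lem:shapes}
There exist a countable simplicial set $S$ with one vertex and a functor $D$ with the following properties.
\begin{enumerate}
\item\label{it:unit} On the degeneracies of the vertex, $D$ is the cosimplicial object $\Delta[\bu]$.
\item\label{it:contractible} Each $D_\sigma$ is weakly contractible, and $D_{\partial\sigma}\to D_\sigma$ is injective.
\item\label{it:retract} Each horn $\lambda$ in $S$ has a filler $\sigma$ such that $D_\sigma$ retracts onto $D_\lambda$.
\item\label{it:dimension} The dimension of $D_\sigma$ is bounded in terms of the dimension of $\sigma$.
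\end{enumerate}
\end{lemma}

\begin{proof}
Property \eqref{it:contractible} implies that $K\mapsto D_K$ preserves injections. By induction on the number of facets, it also implies that $D_\lambda$ is weakly contractible for every horn.

Call a map \emph{shrinkable} if it has a section that is a homotopy inverse through a chain of fibrewise homotopies. Shrinkable maps are weak equivalences, and they are stable under pullback and composition. The mapping cylinder factors any map $f$ of finite simplicial sets into an injection into $\Cyl(f)$ followed by a shrinkable map.

Start with $S=\Delta[0]$ and $D$ as in \eqref{it:unit}. This settles \eqref{it:retract} for horns of dimension $1$. Given $(S,D)$, attach for every horn $\lambda\colon\Lambda^k_j\to S$ with $k\ge2$ a new filler $\sigma$, with new face $\tau=d_j\sigma$. We extend $D$ to the new simplices by induction on their dimension. The category of simplices is a Reedy category. So to extend $D$ to a simplex $\rho$ is to factor the map $D_{\partial\rho}\to M_\rho$, where $M_\rho$ is the limit of $D$ over the simplices of which $\rho$ is a proper degeneracy \cite[\S\,15.2]{Hi}.

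For non-degenerate $\rho$ the object $M_\rho$ is a point. We put
\[
D_\tau=D_\lambda,\qquad D_\sigma=\Cyl\bigl(D_\lambda\sqcup_{D_{\partial\tau}}D_\lambda\longrightarrow D_\lambda\bigr),
\]
where the arrow is the fold map. Its source is $D_{\partial\sigma}$, and the projection of the cylinder is the retraction required in \eqref{it:retract}.

If $\rho$ is a proper degeneracy of a new non-degenerate simplex $\rho_0$, we put $D_\rho=\Cyl(D_{\partial\rho}\to M_\rho)$. The limit $M_\rho$ is taken over a punctured cube with final object $\rho_0$. Hence $M_\rho\to D_{\rho_0}$ is a composite of pullbacks of the maps $D_{\rho'}\to M_{\rho'}$, for $\rho'$ strictly between $\rho$ and $\rho_0$. It follows that $D_\rho\to D_{\rho_0}$ is shrinkable, and so $D_\rho$ is weakly contractible.

Now repeat this construction countably often. If $\dim D\le b$ on the simplices of dimension less than $k$, the formulas give $\dim D\le kb+1$ on the $k$-simplices, at every stage. This proves \eqref{it:dimension}.
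\end{proof}

\subsection{Globalization}

\begin{theorem}\label{thm:global}
Every local derived groupoid $\cY_\bu$ is an open and closed simplicial subobject of a derived Lie $\infty$-groupoid $\cG_\bu$ with smooth horn maps and $\cG_0=\cY_0$. There is an extension operator from shifted forms on $\cY_\bu$ to shifted forms on $\cG_\bu$ that commutes with the total differential. Both are natural in $\cY_\bu$.
\end{theorem}

\begin{proof}
With $S$ and $D$ as in Lemma~\ref{lem:shapes}, put
\[
\cG_k=\coprod_{\sigma\in S_k}\cY^{D_\sigma}.
\]
This is a simplicial derived manifold, and the degeneracies of the vertex of $S$ contribute $\cY_\bu$. Its horn spaces are $\coprod_\lambda\cY^{D_\lambda}$. Its horn maps are the restrictions $\cY^{D_\sigma}\to\cY^{D_\lambda}$, which are fibrations. By Lemma~\ref{lem:shapes}\eqref{it:retract} each horn map has a global section. So $\cG_\bu$ is a derived Lie $\infty$-groupoid.

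The inclusion $D_\lambda\to D_\sigma$ is anodyne, since both ends are weakly contractible. By the small object argument and finiteness, it is a retract under $D_\lambda$ of a finite composite $D_\lambda\to L$ of pushouts of horn inclusions. The fibration $\cY^L\to\cY^{D_\lambda}$ is smooth, and $\cY^{D_\sigma}$ is a retract of $\cY^L$ over $\cY^{D_\lambda}$. Hence the horn maps of $\cG_\bu$ are smooth.

Since $D_\sigma$ is acyclic, we can choose inductively for each $\sigma\in S_k$ an unnormalized $k$-chain $c_\sigma$ in $D_\sigma$ with $\partial c_\sigma=\sum_i(-1)^ic_{d_i\sigma}$. For the degeneracies of the vertex we take the identity simplex. A $k$-simplex $u$ of $D_\sigma$ gives an evaluation map $\mathrm{ev}_u\colon\cY^{D_\sigma}\to\cY_k$. If $c_\sigma=\sum n_uu$, we extend a form $\alpha$ on $\cY_k$ to $\cY^{D_\sigma}$ as $\sum n_u\mathrm{ev}_u^*\alpha$. This operation commutes with $d$, $\LQ$ and $\delta$. We follow it by the Dold--Kan projection onto normalized cochains, which is a natural cochain map and fixes normalized forms on $\cY_\bu$.
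\end{proof}

\section{Shifted symplectic and lagrangian structures}

In this section we compute the IM-pairing of a transgressed form and deduce the first main theorem.

\subsection{The integration theorem}

\begin{lemma}\label{lem:pairing}
Let $\theta$ be a regular Maurer--Cartan form on $\cY_\bu$ and let $\omega$ be an $m$-shifted symplectic structure on $\cZ$. The IM-pairing of $\tau(\omega)$ satisfies
\[
\lambda(u,v)=\pm\omega_2(Iu,Iv)
\]
for all homogeneous $u,v\in\bT^\red_x\cY$.
\end{lemma}

\begin{proof}
A homogeneous element of $\bT_x^\red\cY$ lies in a single bidegree, say $u\in N_x^{-p}$ and $v\in N_x^{-q}$. Up to sign, $\lambda(u,v)$ is the alternating sum, over all $(p,q)$-shuffles, of the values of $\tau(\omega_2)_{p+q}$ on complementary degeneracies of $u$ and $v$. The shuffles with their signs form an oriented triangulation of $\Delta^p\times\Delta^q$. Hence
\[
\lambda(u,v)=\pm\int_{\Delta^p\times\Delta^q}\omega_{2,x}\bigl(T\theta_p(u),T\theta_q(v)\bigr),
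\]
and the lemma follows from Fubini's theorem.
\end{proof}

\begin{theorem}\label{thm:derived}
Let $\cZ$ be a dg manifold.
\begin{enumerate}
\item\label{it:int} $\cZ$ integrates to a derived Lie $\infty$-groupoid $\cG_\bu$ with smooth horn maps. Each $\cG_k$ is second countable and has finite amplitude.
\item\label{it:symp} Every $m$-shifted symplectic structure $\omega$ on $\cZ$ integrates to an $m$-shifted symplectic form on $\cG_\bu$.
\item\label{it:lag} Let $\cL\subseteq\cZ$ be a lagrangian dg submanifold. Then $\cG_\bu$ can be chosen so that the inclusion is induced by an $m$-shifted lagrangian morphism $\cG'_\bu\to\cG_\bu$, where $\cG'_\bu$ integrates $\cL$.
\end{enumerate}
\end{theorem}

\begin{proof}
\eqref{it:int}~Apply Thm.~\ref{thm:global} to the local derived groupoid of Thm.~\ref{thm:local}. The amplitude is finite by Lemma~\ref{lem:shapes}\eqref{it:dimension}.

\eqref{it:symp}~The extension of $\tau(\omega)$ is a closed $m$-shifted $2$-form on $\cG_\bu$. Its IM-pairing is computed on $\cY_\bu$, and non-degeneracy can be tested on the quasi-isomorphic subcomplex $\bT_x^\red\cY$. By Lemma~\ref{lem:pairing}, the bijection $I$ identifies the differential and the pairing of this complex with $\ell_x$ and $\omega_2$, up to a sign in each degree. Such signs do not change cocycles, coboundaries, or the perfectness of the pairing on cohomology.

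\eqref{it:lag}~Choose the metric so that the body of $\cL$ is totally geodesic, and the connections so that along it they preserve the subbundles defining $\cL$. Then the charts $\kappa_x$ of $\cZ$ restrict to those of $\cL$. Since $\gamma$ acts only on the form factor, the gauge conditions for $\cL$ and for $\cZ$ agree. So an open simplicial neighbourhood $\cY'_\bu$ of the constant simplices in the local integration of $\cL$ maps to $\cY_\bu$. The form $\tau(\omega)$ vanishes on $\cY'_\bu$. By the naturality in Thm.~\ref{thm:global} we get a morphism $\cG'_\bu\to\cG_\bu$ along which the extended form vanishes. On reduced tangent complexes the lagrangian condition becomes, up to signs, the hypothesis on $T_x\cZ/T_x\cL\to T^*_x\cL[m]$.
\end{proof}

\subsection{The BV and BFV models}

\begin{example}
A solution of the classical master equation in finitely many variables, as in \cite{FK} but with smooth coefficients, defines a dg manifold with a symplectic form of degree $-1$. Here $\cZ^+$ is the Koszul--Tate model of the critical locus of the action. By Thm.~\ref{thm:derived} it is the space of objects of a $(-1)$-shifted symplectic derived Lie $\infty$-groupoid that integrates the gauge symmetries. In the same way a BFV charge gives a $0$-shifted symplectic derived Lie $\infty$-groupoid, which is a global model of the reduced phase space. In neither case does the gauge algebra have to close off shell, or to come from a group action.
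\end{example}

\begin{example}\label{ex:bfv}
Let $(M,\omega_M,\mu)$ be a hamiltonian $K$-space. Its BFV model is $\cZ=\mathfrak k[1]\times\mathfrak k^*[-1]\times M$, with ghosts $c$, antighosts $p$ and symplectic form $\omega_M+\langle dp,dc\rangle$. Then $\cZ^+$ is the derived zero locus of $\mu$, and the symplectic quotient of \cite[\S\,7.4]{CDSZ} is the action groupoid $K\ltimes\cZ^+$.

Write an $l$-simplex of its nerve as $(z;g_0,\dots,g_l)$, with $g_0=1$ and vertices $g_i^{-1}z$. Suppose all $g_i^{-1}g_j$ lie in a fixed small neighbourhood of $1$. Then the equation $\sum t_i\log(g^{-1}g_i)=0$ defines a smooth map $g\colon\Delta^l\to K$, and
\[
\theta_l=(g^{-1}dg,\ g^{-1}z)
\]
is a Maurer--Cartan form. Its period map is, up to signs, the identity of $\mathfrak k\to T_xM\to\mathfrak k^*$. So the quotient integrates the BFV model.

The transgression has only two components, since $c$ pulls back to a $1$-form on the simplex and the other coordinates to functions. The first is $\omega_M$. For the second, take an edge $g(t)=\exp t\xi$. We get
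\[
\pm d\int_0^1\bigl\langle p,\Ad_{\exp t\xi}\,d\xi\bigr\rangle\,dt=\pm d\langle p,dg_1\,g_1^{-1}\rangle,
\]
which is the canonical form of $T^*[-1]K$. Up to sign conventions these are the two components of the reduced symplectic form in \cite{CDSZ}, as was anticipated in \cite[\S\,7.4.2]{CDSZ}.
\end{example}

\section{Lie \texorpdfstring{$n$}{n}-algebroids and Courant algebroids}

In this section $\cZ$ is a Lie $n$-algebroid over $M$, and $\cY_\bu\subseteq\cG_\bu$ are as constructed above. We put $r_p=\dim T_x^{-p}\cZ$ and $m_k=\sum_p\binom kpr_p$. We pass to classical loci, cut the dimensions down to $m_k$, and truncate.

\subsection{The classical locus and its differentiation}

\begin{lemma}\label{lem:classical}
$G_\bu=\pi_0(\cG_\bu)$ is a Lie $\infty$-groupoid with tangent complex $\bT^\red\cG$.
\end{lemma}

\begin{proof}
Since $\cG_0=M$ and the horn maps are smooth, the tangent complexes of $\cG_k$ and of the horn spaces have cohomology only in degree $0$.

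Consider any derived manifold with this property, near a classical point $x_0$. Its classical locus is the zero set of a section $s$ of the bundle $T^1$. The equation $Q^2=0$ gives $b\circ s=0$ for a bundle map $b\colon T^1\to T^2$, and $\ker b_{x_0}=\im d_{x_0}s$. Near $x_0$ the map $b$ is injective on a complement of $\ker b_{x_0}$. So the component of $s$ in $\ker b_{x_0}$ generates the same ideal as $s$. This component is a submersion. Hence the classical locus is a manifold, with tangent space $H^0$.

The horn maps of $G_\bu$ are therefore submersions, by the long exact sequence in cohomology. They are surjective because they have sections.
\end{proof}

We recall the differentiation of a Lie $\infty$-groupoid $G_\bu$ from \cite{Se2,LRWZ}. The simplicial maps from the pair groupoid of $\R^{0|1}$ to $G_\bu$ are represented by a supermanifold $\Lie(G_\bu)$. The action of $\End(\R^{0|1})$ makes it a non-negatively graded dg manifold over $G_0$. Its tangent space in degree $-p$ is identified with that of the tangent complex of $G_\bu$, by evaluating at $(0,\epsilon_1,\dots,\epsilon_p)$ and taking the coefficient of $\epsilon_1\cdots\epsilon_p$. Pulling back a normalized form on $G_p$ by the same evaluation, and taking the same coefficient, gives its \emph{van Est image}. All this depends only on the germs of the $G_k$ along $G_0$.

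\begin{proposition}\label{prop:lie}
We have $\Lie(G_\bu)\cong\cZ$. If $\alpha$ is a form of internal degree $p$ on $\cZ$, the van Est image of $\tau(\alpha)_p$ is $\pm\alpha$.
\end{proposition}

\begin{proof}
A point $z$ of $\cZ$ with values in a supermanifold is the same as a family of dg maps $T[1]\R^{0|1}\to\cZ$ \cite{Se2}. The family pulls back a function $f$ of degree $p$ to
\begin{equation}\label{eq:odd}
f(z)\,(d\epsilon)^p\pm(Qf)(z)\,\epsilon\,(d\epsilon)^p.
\end{equation}
Given $\epsilon_0,\dots,\epsilon_k$, compose it with the affine simplex $\epsilon=\sum t_i\epsilon_i$. This gives a family of dg maps $T[1]\Delta^k\to\cZ$ that are constant modulo nilpotents.

The coefficient of $\epsilon_{i_0}\cdots\epsilon_{i_p}$ in $\epsilon(d\epsilon)^p$ is, up to sign, the Whitney form of the face $(i_0,\dots,i_p)$. Also $(d\epsilon)^p=d(\epsilon(d\epsilon)^{p-1})$ for $p\ge1$. So \emph{every} function on $\cZ$ pulls back to a Whitney form. The gauge conditions therefore hold on every face and in every chart. By the proof of Lemma~\ref{lem:classical} the family is a map to $\pi_0(\cY_k)\subseteq G_k$.

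This construction is simplicial and equivariant for $\End(\R^{0|1})$. It thus defines a morphism of dg manifolds $\cZ\to\Lie(G_\bu)$ over $M$. For $\epsilon_0=0$ we have $\int_{\Delta^p}(d\epsilon)^p=\pm\epsilon_1\cdots\epsilon_p$. Hence the tangent map of this morphism is, up to signs, inverse to the period map, and the morphism is an isomorphism. Formula \eqref{eq:odd} holds for forms too, with $\LQ$ in place of $Q$. Its second term vanishes on the simplex $(0,\epsilon_1,\dots,\epsilon_p)$, which proves the last assertion.
\end{proof}

From now on we normalize the signs in the van Est map so that it inverts $\tau$.

\subsection{Minimal models and truncation}

The following proposition is proved in App.~\ref{app:minimal}.

\begin{proposition}\label{prop:minimal}
There exist a Hausdorff, second countable Lie $\infty$-groupoid $G'_\bu$, with $G'_k$ of pure dimension $m_k$, and a morphism $G'_\bu\to G_\bu$ that is an isomorphism on the components containing constant simplices.
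\end{proposition}

Let $X_\bu=\pi_0(\cX_\bu)$ be the simplicial set of dg maps $T[1]\Delta^k\to\cZ$. For $v\in T^{-n}_x\cZ$, the form $e(v)=n!\,v\,dy$ is a graded map $T[1]\Delta^n\to\cZ$ with constant boundary $x$. It is a dg map exactly when $\ell_xv=0$. The next definition is modelled on \cite{CF}.

\begin{definition}
The \emph{monodromy} of $\cZ$ is the set of all $v\in T_x^{-n}\cZ$, for $x\in M$, such that $\ell_xv=0$ and $e(v)$ is trivial in $\pi_n(|X_\bu|,x)$. It is \emph{uniformly discrete} if some neighbourhood of the zero section contains no non-zero element of it.
\end{definition}

\begin{theorem}\label{thm:algebroid}
Let $\cZ$ be a Lie $n$-algebroid. Let $N=n+1$, or let $N=n$ if the monodromy is uniformly discrete.
\begin{enumerate}
\item There is a Lie $N$-groupoid $H_\bu$ with $\Lie(H_\bu)\cong\cZ$. Each $H_k$ is second countable of pure dimension $m_k$, and it is Hausdorff for $k<N$.
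\item For $m\le n$, every $m$-shifted symplectic structure on $\cZ$ is the van Est image of an $m$-shifted symplectic form on $H_\bu$.
\end{enumerate}
\end{theorem}

\begin{proof}
The horn maps of $G'_\bu$ at level $k$ have fibre dimension $r_k$, so they are local diffeomorphisms for $k>n$. Homotopy of $N$-simplices relative to the boundary is parametrized by
\[
R=\{\,z\in G'_{N+1}\mid d_iz=d_is_0d_1z\text{ for }i\ge2\,\}.
\]
The maps $d_0,d_1\colon R\to G'_N$ are pullbacks of horn maps, so they are local diffeomorphisms. We claim:
\begin{equation}\label{eq:claim}
\text{each point of $G'_N$ has a neighbourhood in which homotopic simplices are equal.}
\end{equation}
For $N=n+1$ this is clear, since homotopic simplices have the same horns.

Let $N=n$, and suppose that $y_\nu\ne y'_\nu$ are homotopic simplices converging to $y$. In the last horn of $s_0y_\nu$, replace the $0$-th face $y_\nu$ by $y'_\nu$. Let $z_\nu$ be the filler of the new horn near $s_0y$. Then $d_{n+1}z_\nu$ is homotopic to $d_{n+1}s_0y_\nu=s_0d_ny_\nu$. These two simplices are distinct. Otherwise $z_\nu$ and $s_0y_\nu$ would be nearby fillers of the same $0$-th horn, and hence equal. After $n$ such steps we may assume that $y_\nu$ and $y$ are constant. Then $y'_\nu$ is a null-homotopic sphere, and for large $\nu$ it lies in $\pi_0(\cY_n)$, close to $M$.

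For small $v$ both $e(v)$ and $de(v)-Q(e(v))$ are Whitney forms, so $e(v)$ lies in the body of $\cY_n$. The boundary and $a$ are local coordinates on this body. Hence $y'_\nu=e(v_\nu)$, with $0\ne v_\nu\to0$. The null-homotopy of $y'_\nu$ gives an element of $G_{n+1}$, and so a map to $X_\bu$ from a contractible simplicial set $D_\sigma\supseteq\partial\Delta[n+1]$. Thus $v_\nu$ lies in the monodromy. This contradicts uniform discreteness and proves \eqref{eq:claim}.

By \eqref{eq:claim}, the quotient $H_N$ of $G'_N$ by homotopy is a possibly non-Hausdorff manifold, and the quotient map is a local diffeomorphism. Let $H_\bu$ be the fundamental $N$-groupoid of the Kan complex $G'_\bu$, as in \cite{He}. It has $H_k=G'_k$ for $k<N$, and for $k>N$ its simplices are in bijection with its horns. By induction on $k$, these horn spaces are manifolds onto which $G'_k$ maps by surjective local diffeomorphisms. Hence all structure maps of $H_\bu$ are smooth, and $H_\bu$ is a Lie $N$-groupoid. Its germ along $M$ is that of $G_\bu$, so $\Lie(H_\bu)\cong\cZ$ by Prop.~\ref{prop:lie}.

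Now pull back the form of Thm.~\ref{thm:derived} along $G'_\bu\to G_\bu\to\cG_\bu$. Only the components of internal degree $0$ survive, and they lie in levels $\le m$. Those in levels below $N$ are already forms on $H_\bu$. If $m=N$, the top component $\Omega$ is normalized and satisfies $\delta\Omega=0$. So $d_0^*\Omega=d_1^*\Omega$ on $R$, and $\Omega$ descends to $H_N$. The resulting form is closed, since this can be checked on $G'_\bu$. It is non-degenerate by Lemmas~\ref{lem:pairing} and~\ref{lem:classical}, and its van Est image is given by Prop.~\ref{prop:lie}.
\end{proof}

\subsection{Courant algebroids}

By \cite{Ro}, a Courant algebroid $E\to M$ with anchor $\rho$ is the same as a Lie $2$-algebroid $\cZ_E$ with a $Q$-invariant symplectic form $\omega_E$ of degree $2$. The tangent complex of $\cZ_E$ is
\[
T^*M\xrightarrow{\ \rho^*\ }E\xrightarrow{\ \rho\ }TM.
\]

\begin{corollary}\label{cor:courant}
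For every Courant algebroid $E\to M$ there is a Lie $3$-groupoid $H_\bu$ with $\Lie(H_\bu)\cong\cZ_E$ and
\[
H_0=M,\qquad\dim H_1=\dim M+\rk E,\qquad\dim H_2=2\dim M+2\rk E.
\]
It carries a $2$-shifted symplectic form that consists of a single closed, normalized, multiplicative $2$-form on $H_2$, with van Est image $\omega_E$. If the monodromy is uniformly discrete, and in particular if $E$ is transitive, then $H_\bu$ can be taken to be a Lie $2$-groupoid.
\end{corollary}

\begin{proof}
Apply Thm.~\ref{thm:algebroid} with $m=n=2$. If $\rho$ is surjective, then $\rho^*$ is injective, so the monodromy is zero.
\end{proof}

\appendix

\section{Minimal models}\label{app:minimal}

In this appendix we prove Prop.~\ref{prop:minimal}. The idea is that of a minimal Kan complex, which was first used in Lie theory in \cite{RW}. Since the cohomology of the tangent complex may jump, we use transversals to the homotopy classes instead of sets of representatives.

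The horn maps of $G_\bu$ are submersions, so $TG_\bu\to G_\bu$ is a Kan fibration of simplicial sets. For $x\in G_k$ let $Z_x\subseteq T_xG_k$ be the space of vectors all of whose faces vanish. Let $B_x\subseteq Z_x$ be the subspace of vectors that are fibrewise homotopic to $0$ relative to the boundary. We use two standard consequences of the covering homotopy property; cf.\ \cite[Ch.~I]{GJ}.
\begin{enumerate}[label=(\alph*)]
\item\label{it:a} For $z\in G_{k+1}$, the space $B_{d_jz}$ consists of the $j$-th faces of those vectors at $z$ whose other faces vanish. In particular $B$ is the image of a vector bundle map.
\item\label{it:b} Lifting the contraction of $x$ to its last vertex identifies $Z_x/B_x$ with the cohomology in degree $-k$ of the tangent complex at that vertex. We denote its dimension by $h_k$.
\end{enumerate}

We construct $G'_k$ as a disjoint union of manifolds $G'_\sigma$, indexed by the $k$-simplices of a simplicial set $\Sigma$ of labels. A simplicial operator $\alpha$ will map $G'_\sigma$ to $G'_{\alpha^*\sigma}$. Let $G'_\lambda$ and $G'_{\partial\sigma}$ be the spaces of horns and of boundaries with given labels, and put
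\[
W_\sigma=G'_{\partial\sigma}\times_{G^{\partial\Delta[k]}}G_k.
\]
Call $G'_\sigma$ \emph{good} if it has dimension $m_k$ and, at each of its points, its tangent space and $B$ together span $TW_\sigma$.

\begin{lemma}\label{lem:good}
Suppose that the manifolds of all proper faces of a $k$-simplex $\sigma$ are good. Then $W_\sigma$ is a manifold. For each horn $\lambda$ of $\sigma$, the space $G'_\lambda$ is a manifold of dimension $m_k-r_k$, and $W_\sigma\to G'_\lambda$ is a submersion. If $G'_\sigma$ is good, then $G'_\sigma\to G'_\lambda$ is a submersion too. For the $0$-th horn, $B$ has codimension at most $r_k$ in the vertical tangent space $V$ of $W_\sigma\to G'_\lambda$.
\end{lemma}

\begin{proof}
We use induction on $k$. A horn is built from a vertex by filling horns of lower dimension. So $G'_\lambda$ is a manifold, and it has the dimension $m_k-r_k$ of the horn space of $G_\bu$ along $M$.

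Let $\lambda$ be the $j$-th horn and put $U=G'_\lambda\times_{G^{\Lambda^k_j}}G_k$. Then $W_\sigma=U\times_{W_{d_j\sigma}}G'_{d_j\sigma}$. By \ref{it:a}, the vertical vectors of the submersion $U\to G'_\lambda$ map onto $B$. As $G'_{d_j\sigma}$ is good, the fibre product is transverse and is a submersion over $G'_\lambda$. Since $B$ is vertical, a good $G'_\sigma$ is also a submersion over $G'_\lambda$.

Let $w\in W_\sigma$ lie over $x\in G_k$. Let $y\in G'_{d_0\sigma}$ be its $0$-th face, and let $w'$ be the image of $y$ in $W_{d_0\sigma}$. Let $V'_y$ be the vertical space of the $0$-th horn map at $y$, which has dimension $r_{k-1}$. (For $k=1$ we read $V'_y=V_{w'}=T_yM$.) By \ref{it:a} and goodness, the sequence
\[
0\longrightarrow Z_x/B\longrightarrow V_w/B\xrightarrow{\ d_0\ }V'_y\longrightarrow V_{w'}/B\longrightarrow0
\]
is exact. Hence $\dim V_w/B=h_k+r_{k-1}-\dim V_{w'}/B$ by \ref{it:b}. The same recursion holds for the constant simplices of $G_\bu$ at the last vertex of $x$. There $\dim V=r_k$, so $\dim V_w/B\le r_k$.
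\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:minimal}]
Start with $\Sigma=\Delta[0]$, and take for its $k$-simplex the union of the components of $G_k$ that meet $M$. These manifolds are good.

Let $q\ge1$. Suppose that the non-degenerate labels constructed so far have dimension less than $q$, and that all $G'_\sigma$ are good. Then $W=(G')^{\partial\Delta[q]}\times_{G^{\partial\Delta[q]}}G_q$ is a manifold by Lemma~\ref{lem:good}. Given $w\in W$, attach a new $q$-simplex $\tau$ to $\Sigma$ along the labels of the boundary of $w$. We construct good manifolds $G'_\sigma$ for $\tau$ and all its degeneracies, by induction on $k=\dim\sigma$. Each will have a base point lying over the corresponding degeneracy $w_\sigma\in W_\sigma$ of $w$. We replace $W_\sigma$ by its part over the component of $G_k$ below $w_\sigma$. Let $\lambda$ be the $0$-th horn of $\sigma$.

\emph{Step 1: vector fields.} By Lemma~\ref{lem:good} there are vertical vector fields $\xi_1,\dots,\xi_{r_k}$ on $W_\sigma$ that span $V/B$ on a neighbourhood $O_\sigma$ of $w_\sigma$. If $k>n$, then $V=B$ everywhere and we take $O_\sigma=W_\sigma$.

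If $k\le n$, we shrink the manifolds already built for $\tau$ and its degeneracies. We keep only those points whose images in the spaces $W_\sigma$ of level $k$, under all simplicial operators, lie in the sets $O_\sigma$. These are finitely many open conditions. They hold at the base points and are preserved by faces and degeneracies. Only finitely many such shrinkings occur in all. So we may assume that $O_\sigma$ contains all degenerate simplices of $W_\sigma$.

\emph{Step 2: a section through the degenerate simplices.} Choose an embedding $f\colon W_\sigma\to\R^l$. It embeds $W_\sigma$ in $G'_\lambda\times\R^l$, where it has a fibrewise tubular neighbourhood. Form $\nu(f)$ as in \eqref{eq:normalize}, using only those $e_i$ that fix the label $\sigma$. Then $f-\nu(f)$ is a function on $G'_\lambda$, and it agrees with $f$ on degenerate simplices. Composing it with the tubular retraction gives a section $c\colon L\to W_\sigma$, defined on a neighbourhood $L\subseteq G'_\lambda$ of the horns of the degenerate simplices, whose image contains these simplices. For $\sigma=\tau$ we take any local section through $w$.

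\emph{Step 3: thickening.} Map $(b,u)\in L\times\R^{r_k}$ to the image of $c(b)$ under the time-one flow of $\sum u_i\xi_i$. Let $G'_\sigma$ be the open set where this map is defined and where its tangent image and $B$ span $TW_\sigma$. It has dimension $m_k$, so it is good. By Step~1 it contains $(b,0)$ whenever $b$ is the horn of a degenerate simplex or of $w_\sigma$. Define the faces on $G'_\sigma$ through $W_\sigma$, and define the degeneracy $s_i$ by $y\mapsto(b,0)$, where $b$ is the horn of $s_iy\in W_\sigma$. The simplicial identities hold because $c(b)=s_iy$.

By \ref{it:a} and goodness, every point of some neighbourhood of $w$ in $W$ is homotopic, relative to its boundary, to the image of a point of $G'_\tau$. Countably many such neighbourhoods cover $W$. We attach the corresponding labels and pass to $q+1$. This completes the construction of $G'_\bu$.

Its horn maps are submersions by Lemma~\ref{lem:good}. To see that they are surjective, take a horn in $G'_\bu$ and fill its image in $G_\bu$. The missing face is homotopic, relative to its boundary, to the image of a simplex of $G'_\bu$. By the Kan condition in $G_\bu$ we may choose the filler to have that image as its face. The filler is then a point of $W$, so it has the same boundary as some simplex of $G'_\bu$. This simplex fills the horn.
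\end{proof}

\end{document}
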